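\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Mp}{\mathbb R^{3\times3}_+}
\newcommand{\id}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title[Partial regularity in three-dimensional finite elasticity]{Partial regularity of energy minimizers in three-dimensional compressible finite elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
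We prove partial regularity for minimizers of three-dimensional elastic energies that blow up as the Jacobian tends to zero. On an open set of full measure, every minimizer is a $C^{1,\gamma}$ local diffeomorphism and solves the equilibrium equations. The result covers Ogden materials with leading exponent greater than three, arbitrary powers of the cofactor and of the determinant, and a logarithmic barrier. The main step is a cut-off theorem for orientation-preserving Sobolev maps. For small loads the singular set avoids any given compact subset of the body, and linearized elasticity is recovered in $C^{1,\gamma}_{\rm loc}$. In particular this holds for the pure traction problem on a Lipschitz domain, with no condition on the axes of equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be the region occupied by a hyperelastic body at rest. The total energy of a deformation $y:\Omega\to\R^3$ under dead loads is
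\begin{equation}\label{energy}
\mathcal G(y;\mathcal L):=\int_\Omega\W(\nabla y)\,dx-\mathcal L(y-\id),\qquad
\mathcal L(v):=\int_\Omega f\cdot v\,dx+\int_{\partial\Omega}g\cdot v\,dS,
\end{equation}
where $\id$ is the identity map and $f$, $g$ are the body and surface forces. Since matter can be neither inverted nor compressed to zero volume, one requires
\begin{equation}\label{barrier}
\W(F)=+\infty\quad\text{if }\det F\le0,\qquad \W(F)\to+\infty\quad\text{as }\det F\to0^+.
\end{equation}
Ball \cite{B1} proved that minimizers exist if $\W$ is polyconvex and coercive. It is a long-standing problem to decide how regular they are, and whether they satisfy the equilibrium equations
\begin{equation}\label{EL}
-\dive D\W(\nabla y)=f,
\end{equation}
see \cite[Section 2]{B3}. For finite integrands of polynomial growth, Evans \cite{E} showed that minimizers are smooth outside a closed null set. As far as we know, no such theorem is available in three dimensions for a compressible material obeying \eqref{barrier}.

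The same gap affects the justification of linear elasticity. For loads $h\mathcal L$ with $h$ small, the implicit function theorem gives solutions to \eqref{EL}, but it needs a smooth domain and regular loads \cite{V}. Variational methods allow rough data \cite{DNP}. For the pure traction problem, Mainini, Ognibene and Percivale \cite{MOP} showed that the linear solution is the weak limit of constrained local minimizers of \eqref{energy}, for every equilibrated load on a Lipschitz domain. However, these minimizers are not known to satisfy \eqref{EL} on any open set.

In this paper we prove partial regularity under \eqref{barrier}. A model case is
\begin{equation}\label{model}
\W(F)=a_1|F|^p+a_2|\cof F|^q+a_3(\det F)^r-a_4\log\det F,\qquad p>3,\quad q,r\ge1,\quad a_i>0,
\end{equation}
with no relation among the exponents. Our main result (Theorem \ref{TH1}) states that every minimizer is a $C^{1,\gamma}$ local diffeomorphism solving \eqref{EL} on an open set of full measure. The data may be large, and no pointwise bound on $\nabla y$ or on its inverse is assumed. The underlying estimate (Theorem \ref{TH2}) also shows that the local minimizers of \cite{MOP} are regular solutions of the equilibrium equations on any $\Omega'\Subset\Omega$ when $h$ is small, and that they converge to the linear solution in $C^{1,\gamma}(\overline{\Omega'})$ after rescaling.

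The obstacle is the lack of comparison maps. If $y$ is close to $\id$ in energy, its gradient can still be arbitrary on a small set. Hence the usual interpolation $\id+\zeta(y-\id)$ may reverse orientation and have infinite energy. We prove that $y$ can nevertheless be joined to $\id$ across a shell, with positive Jacobian and with the energy bound that interpolation gives in the unconstrained theory (Theorem \ref{TH3}).

Two restrictions are used in an essential way: $p>3$, and the blow-up in \eqref{barrier} is logarithmic or a small power. We do not treat Mooney--Rivlin materials, strong barriers such as $(\det F)^{-2}$, or the isochoric-volumetric examples of \cite{MOP}. All the results concern interior regularity.

\subsection*{Plan of the paper}
Section \ref{main} contains the hypotheses and the statements. Section \ref{classical} compares them with earlier work and indicates where the ideas of the proof come from. The proofs occupy Section \ref{proofs}. Section \ref{example} shows that the exceptional set cannot be dispensed with.

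\section{Main results}\label{main}

Throughout, $\Omega\subset\R^3$ is a bounded Lipschitz domain, $\Mp$ is the set of matrices with positive determinant, $I$ is the identity matrix and $B_R:=B_R(0)$. Maps in $W^{1,p}$, $p>3$, are identified with their continuous representatives.

\subsection*{Assumptions on the elastic energy density}
Fix $p>3$ and $q,r\ge1$. Let $b:(0,\infty)\to[0,\infty)$ be continuous and nonincreasing, with $b(0^+)=+\infty$, and suppose that for some $s\in(0,1/6)$
\begin{equation}\label{b}
1+b(\lambda t)\le C\lambda^{-s}(1+b(t))\qquad\forall\,\lambda\in(0,1],\ t>0.
\end{equation}
Examples are $t^{-s}$ and any positive power of $\log^+(1/t)$. Set
\[
\Theta(F):=1+|F|^p+|\cof F|^q+(\det F)^r+b(\det F)\quad\text{on }\Mp,
\]
and $\Theta:=+\infty$ elsewhere. If $A,A'$ range in a compact subset of $\Mp$, then
\begin{equation}\label{mult}
\Theta(AFA')\le C\,\Theta(F).
\end{equation}
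We always assume that
\begin{equation}\label{W1}\tag{$\W1$}
\W\in C^2(\Mp),\qquad \W=+\infty\ \text{ outside }\Mp,
\end{equation}
\begin{equation}\label{W2}\tag{$\W2$}
C^{-1}\Theta(F)-C\le\W(F)\le C\,\Theta(F),\qquad |D\W(F)F^T|\le C\,\Theta(F)\qquad\forall\,F\in\Mp.
\end{equation}
Next comes strict quasiconvexity on an open set $\mathcal O\subset\Mp$: for every compact $K\subset\mathcal O$ there is $c_K>0$ such that
\begin{equation}\label{W3}\tag{$\W3$}
\int_{B_1}\big(\W(A+\nabla\varphi)-\W(A)\big)\ge c_K\int_{B_1}\min\{1,|\nabla\varphi|^2\}\qquad\forall\,A\in K,\ \varphi\in W^{1,p}_0(B_1,\R^3).
\end{equation}
In the results on small loads, \eqref{W3} is replaced by
\begin{equation}\label{W4}\tag{$\W4$}
\W(I)=0,\qquad \W(F)\ge c_0\dist(F,SO(3))^2\quad\text{for some }c_0>0\text{ and all }F.
\end{equation}

\subsection*{Model energy densities}
Let $\lambda_1,\lambda_2,\lambda_3$ be the singular values of $F\in\Mp$ and let $\phi_\alpha(t):=t^\alpha-1-\alpha\log t$. The Ogden energies with logarithmic barrier and stress-free reference state are
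\begin{equation}\label{ogden}
\W(F)=\sum_i a_i\sum_k\phi_{\alpha_i}(\lambda_k)+\sum_j a_j'\sum_{k<l}\phi_{\beta_j}(\lambda_k\lambda_l)+a''\phi_r(\det F),
\end{equation}
where the sums are finite, the coefficients are positive and $\alpha_i,\beta_j,r\ge1$. Suppose that $p:=\max\alpha_i>3$, and let $q:=\max\beta_j$ (or $q:=1$ if the second sum is absent). Then \eqref{W1}, \eqref{W2} and \eqref{W4} are checked directly in terms of the $\lambda_k$.

Condition \eqref{W3} holds with $\mathcal O=\Mp$. Indeed, $\W$ is a sum of convex functions of $F$, of $\cof F$ and of $\det F$ \cite{B1}, and the minors are null Lagrangians in $W^{1,p}$. One summand is a positive multiple of $\Phi(F):=\Tr(F^TF)^{p/2}$. Since $\Phi$ is convex as a function of $F^TF$,
\[
\Phi(A+X)-\Phi(A)-D\Phi(A):X\ge\tfrac p2\,(A^TA)^{p/2-1}:X^TX\ge c_K|X|^2 .
\]
In the same way, \eqref{model} satisfies \eqref{W1}--\eqref{W3} with $\mathcal O=\Mp$.

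\subsection*{Minimizers and excess}

\begin{definition}[{\bf minimizer}]\label{defmin}
Let $f\in L^\infty_{\rm loc}(\Omega,\R^3)$. A map $y\in W^{1,p}(\Omega,\R^3)$ with $\W(\nabla y)\in L^1(\Omega)$ is a \emph{minimizer with body force $f$} if
\[
\int_B\big(\W(\nabla y)-f\cdot y\big)\le\int_B\big(\W(\nabla\tilde y)-f\cdot\tilde y\big)
\]
for every ball $B\Subset\Omega$ and every $\tilde y\in y+W_0^{1,p}(B,\R^3)$.
\end{definition}

\begin{remark}
This includes the global minimizers of \eqref{energy} under displacement, traction or mixed boundary conditions. It also includes minimizers under the injectivity constraint of Ciarlet and Ne\v cas \cite{CN}. Indeed, for a map of finite energy the number of preimages in $B$ of almost every point equals the degree, so it depends only on the values on $\partial B$.
\end{remark}

The deviation of $F$ from a matrix $A\in\Mp$ is measured by
\[
e_A(F):=\min\{1,|F-A|^2\}\,\Theta(F).
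\]
This is comparable to $|F-A|^2$ near $A$ and to $\Theta(F)$ away from $A$. Hence, for $A,A'$ in a compact subset of $\Mp$,
\begin{equation}\label{eprop}
\begin{gathered}
|F-A|^2+|F-A|^p\le Ce_A(F),\qquad \Theta(F)\le C(1+e_A(F)),\\
e_{A'}(F)\le C\big(e_A(F)+|A-A'|^2\big),\qquad C^{-1}e_A(F)\le e_I(A^{-1}F)\le Ce_A(F).
\end{gathered}
\end{equation}

\subsection*{Main results}

\begin{theorem}\label{TH1}
Assume \eqref{W1}, \eqref{W2}, and \eqref{W3} with $\mathcal O=\Mp$. Let $y$ be a minimizer with body force $f\in L^\infty_{\rm loc}(\Omega,\R^3)$. Then there is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that
\[
y\in C^{1,\gamma}_{\rm loc}(\Omega_0,\R^3)\quad\forall\,\gamma\in(0,1),\qquad \det\nabla y>0\ \text{ everywhere in }\Omega_0,
\]
and \eqref{EL} holds in the sense of distributions in $\Omega_0$. If $\W\in C^\infty(\Mp)$ and $f$ is smooth, then $y$ is smooth in $\Omega_0$.
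\end{theorem}

The theorem follows from a local estimate.

\begin{theorem}\label{TH2}
Assume \eqref{W1}, \eqref{W2}, and \eqref{W3} on an open set $\mathcal O$. Given a compact $K\subset\mathcal O$ and $\gamma\in(0,1)$, there are $\eps_0,C>0$ with the following property. If $y$ is a minimizer with body force $f$, $B_R(x_0)\Subset\Omega$, $A\in K$ and
\[
Y:=\fint_{B_R(x_0)}e_A(\nabla y)+R^2\|f\|^2_{L^\infty(B_R(x_0))}\le\eps_0,
\]
then $\nabla y$ is H\"older continuous in $B_{R/2}(x_0)$, and on this ball
\[
\sup|\nabla y-A|+R^\gamma[\nabla y]_{C^{0,\gamma}}\le C\sqrt Y.
\]
\end{theorem}

The main ingredient is the next statement, in which minimality plays no role.

\begin{theorem}[{\bf cut-off}]\label{TH3}
There is a constant $C$, depending only on $\Theta$, such that for all $0<\rho<R\le1$ there is $\eps>0$ for which the following holds. If $y\in W^{1,p}(B_1,\R^3)$ and
\[
\int_{B_1}\big(e_I(\nabla y)+|y-\id|^2\big)\le\eps,
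\]
then there are $y^+,y^-\in W^{1,p}(B_1,\R^3)$ with
\[
y^+=\id,\ \ y^-=y\quad\text{in }B_\rho,\qquad\quad y^+=y,\ \ y^-=\id\quad\text{in }B_1\setminus B_R,
\]
\begin{equation}\label{cut}
\int_{B_R\setminus B_\rho}e_I(\nabla y^\pm)\le C\int_{B_R\setminus B_\rho}\Big(e_I(\nabla y)+\frac{|y-\id|^2}{(R-\rho)^2}\Big).
\end{equation}
In particular $\det\nabla y^\pm>0$ almost everywhere.
\end{theorem}

We turn to small loads. Here weak convergence to linear elasticity improves by itself.

\begin{corollary}\label{CR1}
Assume \eqref{W1}, \eqref{W2} and \eqref{W4}. For small $h>0$ let $y_h=\id+hu_h$ be a minimizer with body force $hf$, where $f\in L^\infty_{\rm loc}(\Omega,\R^3)$. Suppose that $\int_\Omega\W(\nabla y_h)\le Ch^2$ and that $u_h\rightharpoonup u_*$ in $H^1(\Omega,\R^3)$ as $h\to0$. Let $\Omega'\Subset\Omega$ be open and $\gamma\in(0,1)$. Then, for $h$ small enough, $y_h\in C^{1,\gamma}(\overline{\Omega'},\R^3)$,
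\[
\det\nabla y_h>0\qquad\text{and}\qquad-\dive D\W(\nabla y_h)=hf\qquad\text{in }\Omega'.
\]
Moreover $u_h\to u_*$ in $C^{1,\gamma}(\overline{\Omega'},\R^3)$.
\end{corollary}

For the mixed problem, the energy bound and the weak convergence are provided by \cite{DNP}. For the pure traction problem, let $f\in L^{6/5}(\Omega,\R^3)\cap L^\infty_{\rm loc}(\Omega,\R^3)$ and $g\in H^{-1/2}(\partial\Omega,\R^3)$. Suppose that $\mathcal L$ is equilibrated, that is, it vanishes on infinitesimal rigid displacements. With $\mathbb Eu:=\mathrm{sym}\nabla u$, the local minimizers of \cite{MOP} are the solutions, for large $M$, of
\begin{equation}\label{constr}
\min\Big\{\mathcal G(\id+hu;h\mathcal L):\ u\in H^1(\Omega,\R^3),\ \int_\Omega\curl u=0,\ \int_\Omega|\mathbb Eu|^2\le M^2\Big\}.
\end{equation}

\begin{corollary}\label{CR2}
Let $\W$ be frame indifferent and polyconvex and satisfy \eqref{W1}, \eqref{W2}, \eqref{W4}. Let $\mathcal L$ be as above and $M$ large enough, and let $u_h$ solve \eqref{constr} with $\int_\Omega u_h=0$. Then the conclusions of Corollary \ref{CR1} hold, where $u_*$ is the minimizer of
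\[
\frac12\int_\Omega D^2\W(I)\,\mathbb Eu:\mathbb Eu-\mathcal L(u)
\]
over $H^1(\Omega,\R^3)$ normalized by $\int_\Omega u_*=\int_\Omega\curl u_*=0$.
\end{corollary}

\section{The classical approaches to regularity}\label{classical}

Under \eqref{barrier}, one way to prove that a minimizer is regular is to identify it with a solution given by the implicit function theorem. Zhang \cite{Z} did this for the displacement problem with small smooth data. The argument is global, so it gives no information if the data are large, or rough on some part of the boundary.

The local theory starts with Evans \cite{E} and Acerbi and Fusco \cite{AF2}. It has been extended to classes of finite polyconvex integrands \cite{FH} and to quasiconvex integrands with $(p,q)$-growth \cite{S,GK}. These works build comparison maps by interpolation or smoothing, and their hypotheses exclude \eqref{barrier}. In the plane there are results with a constraint on the Jacobian that start from some a priori regularity, such as \cite{BOP} for $C^{1,\beta}$ equilibria and \cite{EG} for nondegenerate Lipschitz area-preserving minimizers. For recent progress on planar polyconvex integrals, including a singular minimizer, see \cite{GT1,GT2}.

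Once Theorem \ref{TH3} is available, we follow the blow-up scheme of Evans, using variations in the deformed configuration as in \cite{B3}. The proof of Theorem \ref{TH3} has three stages.

First, Lipschitz truncation \cite{AF1} reduces the problem to a map $w$ that equals $\id$ outside a small open set and is close to $\id$ on the scale of each Whitney cube. As in \cite{CD}, maps are composed and not added, in order to preserve orientation.

Second, we transplant $w$ by immersions to the walls of smaller and smaller cubes, which accumulate where the map has to become the identity. Pulling back a near-identity map by an immersion is the idea of Kirby's torus trick \cite{K,EK}. The use of shrinking copies of bounded distortion is due to Sullivan \cite{Su}.

Third, each cube has to be filled. In topology this is done by the Schoenflies theorem, whose proofs compose the map with its inverse. Such compositions need not be Sobolev maps. We keep only the idea, found in Brown's proof \cite{Br}, of collapsing the inside to a point. Then we squeeze the collapsed region to \emph{zero volume}, without trying to reduce its diameter. This costs a finite amount of energy because of \eqref{b}.

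\section{Proof of the main results}\label{proofs}

If a Sobolev map $w$ has $\det\nabla w>0$ a.e., then by the area formula the preimage of a null set is null. Hence the chain rule holds a.e.\ for $\pi\circ w$ whenever $\pi$ is Lipschitz. We use this fact without further mention. We begin with the filling of a cube, and write $|x|_\infty:=\max_i|x_i|$.

\begin{lemma}\label{fill}
Let $Q=[-1,1]^3$, $c\in(0,1/5)$ and $N:=\{1-5c<|x|_\infty<1\}$. Let $w\in W^{1,p}(N,\R^3)$ satisfy $|w-\id|\le c$ and $\int_N\Theta(\nabla w)\le E$. Then there is $\bar w\in W^{1,p}(Q,\R^3)$ such that $\bar w=w$ near $\partial Q$, $|\bar w|\le2$ and
\[
\int_Q\Theta(\nabla\bar w)\le C(\Theta,c,E).
\]
\end{lemma}

\begin{proof}
Let $\alpha:=1-3/p$. Since $s<1/6$, we can fix $\beta\ge1$ so large that $\nu:=1+2\beta+2/\alpha$ satisfies
\begin{equation}\label{beta}
3\nu s+(1+s)/\alpha<\beta .
\end{equation}

\textbf{Step 1 (collapse).}
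Set
\[
\tau(z):=\min\{1,\,c^{-1}(|z|_\infty-1+3c)^+\},\qquad \pi(z):=\tau(z)^\nu z.
\]
The function $t:=\tau\circ w$ vanishes where $|x|_\infty\le1-4c$ and equals $1$ where $|x|_\infty\ge1-c$. Extend it by these constants to $\R^3$. By Morrey's inequality, $[t]_{C^{0,\alpha}}\le C$.

Let $w_0:=\pi\circ w$, extended by $0$ to the inner cube. Then $w_0\in W^{1,p}(Q,\R^3)$, $|w_0|\le2t^\nu$, and $w_0=w$ near $\partial Q$. We have $\nabla\pi=\tau^\nu I+\nu\tau^{\nu-1}z\otimes\nabla\tau$ and $z\cdot\nabla\tau\ge0$. Therefore, a.e.\ in $Q\cap\{t>0\}$,
\begin{equation}\label{Pi}
\nabla w_0=\Pi\,\nabla w,\qquad|\Pi|\le Ct^{\nu-1},\qquad\det\Pi\ge t^{3\nu}.
\end{equation}
It remains to get rid of the volume of $\{t=0\}$.

\textbf{Step 2 (squeezing).}
Write $x=(x_1,x')$ and let $\nabla'$ be the gradient in $x'$. Put
\[
\mu_m:=2^{-\beta m},\qquad \ell_m:=\kappa\,2^{-m/\alpha},
\]
with $\kappa\in(0,1)$ so small that $t$ oscillates by less than $2^{-m}$ on sets of diameter at most $3\ell_m$. Starting from $\sigma_0(x):=x_1$, we construct Lipschitz functions $\sigma_m$ on $Q$ such that
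\begin{equation}\label{sig}
\sigma_m=\sigma_{m-1}\ \text{ on }\{t\ge2^{1-m}\},\qquad\mu_m\le\partial_1\sigma_m\le\frac3{\ell_m},\qquad|\nabla'\sigma_m|\le\frac C{\mu_m\ell_m}.
\end{equation}
In particular $\sigma_m=x_1$ near $\partial Q$, and $\sigma_m(\cdot,x')$ is an increasing bijection of $[-1,1]$.

Let $m\ge1$ and take a grid of closed cubes of side $\ell_m$. Let $\chi_m(x')\in[0,1]$ be a periodic function that vanishes on the lines of the projected grid, equals $1$ outside a fraction $\mu_m$ of each square, and satisfies $|\nabla'\chi_m|\le C/(\mu_m\ell_m)$. By averaging over translations, we may place the grid so that
\begin{equation}\label{walls}
\int_{N\cap\{\chi_m<1\}}\Theta(\nabla w)\le\mu_mE.
\end{equation}
Mark the cubes that meet $\{t\le2^{-m}\}$. A \emph{column} is a maximal string of marked cubes, consecutive in the direction $x_1$, together with the unmarked cube that precedes it. Columns have disjoint interiors and are contained in $\{t<2^{1-m}\}$.

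Outside the columns let $\sigma_m:=\sigma_{m-1}$. The function $\varphi:=\sigma_{m-1}-\mu_mx_1$ is nondecreasing in $x_1$. On a column $[a_1,a_2]\times D$ we move all of its growth into the unmarked cube by setting
\[
\tilde\varphi(x):=\varphi(a_1,x')+\big(\varphi(a_2,x')-\varphi(a_1,x')\big)\min\Big\{1,\frac{x_1-a_1}{\ell_m}\Big\},\qquad
\sigma_m:=\sigma_{m-1}+\chi_m(\tilde\varphi-\varphi).
\]
The correction vanishes on the boundary of the column, so $\sigma_m$ is Lipschitz. In the column,
\begin{equation}\label{d1}
\partial_1\sigma_m=(1-\chi_m)\,\partial_1\sigma_{m-1}+\chi_m(\mu_m+\partial_1\tilde\varphi),\qquad
0\le\partial_1\tilde\varphi\le\frac1{\ell_m}\int_{a_1}^{a_2}\partial_1\sigma_{m-1}\,dx_1\le\frac2{\ell_m}.
\end{equation}
Also $|\tilde\varphi-\varphi|\le2$, and $\nabla'\tilde\varphi$ is a convex combination of values of $\nabla'\sigma_{m-1}$. Thus
\[
\|\nabla'\sigma_m\|_\infty\le\|\nabla'\sigma_{m-1}\|_\infty+C/(\mu_m\ell_m).
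\]
Summing this geometric progression and using \eqref{d1}, we obtain \eqref{sig}.

Since $\partial_1\tilde\varphi=0$ in the marked cubes,
\begin{equation}\label{thin}
\partial_1\sigma_m=\mu_m\qquad\text{a.e.\ in }\{t\le2^{-m}\}\cap\{\chi_m=1\}.
\end{equation}
Consider the layers $L_m:=Q\cap\{2^{-m}<t\le2^{1-m}\}$, $m\ge1$. For $m\ge2$, both $L_m$ and the columns of step $m$ lie in $\{t\le2^{1-m}\}$. Hence \eqref{thin} at step $m-1$ and \eqref{d1} give $\partial_1\sigma_m\le3\mu_{m-1}/\ell_m$ a.e.\ in $L_m\cap\{\chi_{m-1}=1\}$. On the rest of $L_m$ we use \eqref{sig} and \eqref{walls}. The result, which is immediate for $m=1$, is
\begin{equation}\label{layer}
\int_{L_m}\Theta(\nabla w)\,\partial_1\sigma_m\le6E\,\frac{\mu_{m-1}}{\ell_m}.
\end{equation}

\textbf{Step 3 (energy).}
The map $S_m(x):=(\sigma_m(x),x')$ is a bi-Lipschitz homeomorphism of $Q$, equal to $\id$ on $\{|x|_\infty\ge1-c\}$. It satisfies $\det\nabla S_m=\partial_1\sigma_m$ and $|(\nabla S_m)^{-1}|\le C/(\mu_m^2\ell_m)$. Let $w_m:=w_0\circ S_m^{-1}$. By \eqref{Pi} and the choice of $\nu$,
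\begin{equation}\label{flat}
(\nabla w_m)\circ S_m=\Pi\,\nabla w\,(\nabla S_m)^{-1},\qquad|\Pi|\,|(\nabla S_m)^{-1}|\le C\ell_m\qquad\text{a.e.\ in }Q\cap\{0<t\le2^{1-m}\}.
\end{equation}
So on $L_m$ the norm, the norm of the cofactor and the determinant of $(\nabla w_m)\circ S_m$ are at most $C$ times those of $\nabla w$. In the other direction,
\[
(\det\nabla w_m)\circ S_m\ge\tfrac13\,2^{-3\nu m}\,\ell_m\det\nabla w\qquad\text{a.e.\ in }L_m.
\]
From \eqref{b}, \eqref{layer} and \eqref{beta} we conclude that
\begin{equation}\label{sum}
\sum_{m\ge1}\int_{S_m(L_m)}\Theta(\nabla w_m)\le C\sum_{m\ge1}\Big(\frac{2^{3\nu m}}{\ell_m}\Big)^s\,\frac{\mu_{m-1}}{\ell_m}\le C.
\end{equation}

Let $Z_m:=S_m(\{t\le2^{-m}\})$, a compact set. By \eqref{thin}, a line $x'=\mathrm{const}$ on which $\chi_m=1$ meets $Z_m$ in length at most $2\mu_m$. The other lines have cross-section at most $C\mu_m$. Hence $|Z_m|\le C\mu_m$.

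For $k\ge m$ we have $S_k=S_m$ on $\{t>2^{-m}\}$. It follows that $w_k=w_m$ on $Q\setminus Z_m=\bigcup_{j\le m}S_j(L_j)$, while $|w_k|\le2^{1-\nu m}$ on $Z_m$. Thus $w_m$ converges uniformly to a map $\bar w$. By \eqref{flat} and \eqref{sig},
\[
\int_{Z_m}|\nabla w_m|^p\le C\ell_m^{p-1}E.
\]
Together with \eqref{sum}, this bounds $w_m$ in $W^{1,p}$, so $\bar w\in W^{1,p}(Q,\R^3)$. Finally, $\bar w=w_m$ on the relatively open sets $Q\setminus Z_m$, which exhaust $Q$ up to a null set. Hence $\int_Q\Theta(\nabla\bar w)$ equals the left-hand side of \eqref{sum}.
\end{proof}

From now on an \emph{immersion} is a smooth map from an open subset of $\R^3$ to $\R^3$ with positive Jacobian. A \emph{homothety} is a map $x\mapsto\lambda x+x_0$ with $\lambda>0$. We need the following case of the Smale--Hirsch theorem \cite{H}. It is the relative form of the local $h$-principle near a polyhedron of positive codimension, see \cite[Section 7.2]{EM}.

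\medskip
\noindent\textbf{(SH)} \emph{Let $P\subset\R^3$ be a closed segment or a closed square, with relative boundary $\partial P$. Let $\psi_0$ be an immersion of a neighborhood of $\partial P$, and let $\Psi:P\to\Mp$ be continuous with $\Psi=\nabla\psi_0$ on $\partial P$. Then there is an immersion $\psi$ of a neighborhood of $P$, equal to $\psi_0$ near $\partial P$, such that $\nabla\psi|_P$ is homotopic to $\Psi$ in $\Mp$ relative to $\partial P$.}
\medskip

Let $\ell(Q)$ denote the side of a cube $Q$. A \emph{graded tiling} of an open set $V$ is a locally finite family of closed dyadic cubes with disjoint interiors and union $V$, such that $\ell(Q)\le2\ell(Q')$ whenever $Q\cap Q'\ne\emptyset$.

\begin{lemma}\label{immersion}
There are $c\in(0,1/20)$, $\Lambda\ge1$ and a finite family $\mathcal I$ of immersions, defined near the closed $20c$-neighborhood of $\partial[-1,1]^3$ and with values in $B_\Lambda$, for which the following holds. Consider a graded tiling, and let a dyadic cube $\hat Q$ be assigned to each tile $Q$ in such a way that
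\[
Q\cap Q'\neq\emptyset\quad\Longrightarrow\quad\hat Q\cap\hat Q'\ne\emptyset\ \text{ and }\ \ell(\hat Q)\le2\ell(\hat Q').
\]
Then there are immersions $\psi_Q$ of neighborhoods of $\partial Q$ such that:
\begin{itemize}
\item[(i)] $\psi_Q$ belongs to $\mathcal I$ after its source and target are rescaled by the homotheties that take $Q$ and $\hat Q$, respectively, to $[-1,1]^3$;
\item[(ii)] $\psi_Q=\psi_{Q'}$ within distance $c\,\ell(Q)$ of $Q\cap Q'$;
\item[(iii)] $\psi_Q=\id$ if $\hat Q'=Q'$ for every tile $Q'$ that meets $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in V$ take a smallest tile containing $x$. The \emph{cell} of $x$ is the relatively open face of this tile, of dimension $0$, $1$, $2$ or $3$, that contains $x$. Since dyadic grids are nested, the cells form a partition of $V$. The relative boundary of a cell is a finite union of cells of lower dimension, and each intersection $Q\cap Q'$ is a union of cells.

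The \emph{pattern} of a cell $P$ consists of $P$ and of all pairs $(Q,\hat Q)$ with $Q\cap\overline P\neq\emptyset$. It determines the cells contained in $\overline P$ and their patterns. Two patterns are \emph{equivalent} if they correspond under two homotheties, one acting on $P$ and the cubes $Q$, the other on the cubes $\hat Q$. These homotheties are then unique. By the hypotheses, only finitely many equivalence classes occur among all tilings and all assignments. Let $H_Q$ be the homothety that takes $Q$ to $\hat Q$. A pattern is \emph{trivial} if all of its maps $H_Q$ coincide.

We assign a germ of immersion $\psi$ along $\overline P$ to each cell $P$ of dimension at most two, by induction on the dimension. For a trivial pattern we take the common homothety. For each of the other classes we choose the germ for one representative, as described below, and transport it by equivalence. Since equivalences are unique, the transported germ extends the germs already assigned on $\partial P$.

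At a vertex we take one of the maps $H_Q$. On an edge we apply (SH), with $\Psi$ a path of positive multiples of $I$. On the boundary of a two-dimensional cell, the loop $\nabla\psi$ is then homotopic to a loop of positive multiples of $I$. It is therefore contractible in $\Mp$, so it has a continuous extension $\Psi$ to the cell, and (SH) applies again.

For each tile $Q$ these germs glue to a germ along $\partial Q$. It is determined by the pattern of the interior of $Q$. We fix one representative map for each class, taking the homothety for the trivial classes, and so define $\psi_Q$. The maps $\psi_Q$ and $\psi_{Q'}$ have the same germ along $Q\cap Q'$, and up to rescaling there are finitely many such pairs. Hence (i) and (ii) hold for $c$ small and $\Lambda$ large. Property (iii) holds by construction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TH3}]
Let $u:=y-\id$, $\Delta:=R-\rho$ and $\rho_k:=\rho+k\Delta/10$. Set
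\[
H:=\big(e_I(\nabla y)+\Delta^{-2}|u|^2\big)\,\mathbf 1_{B_R\setminus B_\rho}.
\]
By \eqref{eprop} and Morrey's inequality, $\|u\|_\infty$ and $\int H$ are as small as we wish if $\eps$ is small in terms of $\rho$ and $R$. The constants $C$ below do not depend on $\rho$, $R$ or $y$.

\textbf{Step 1 (Lipschitz truncation).}
Let $\zeta$ be a cut-off function supported in $B_R\setminus B_\rho$, equal to $1$ on $\{\rho_1\le|x|\le\rho_9\}$, with $|\nabla\zeta|\le C/\Delta$. Put $\bar u:=\zeta u$ on $\R^3$. We may assume $\|u\|_\infty\le\Delta/100$, so that
\[
|\nabla\bar u|^2+|\nabla\bar u|^p\le CH.
\]
Let $\lambda\in(0,1)$ be a small constant, to be fixed in Step 2. With $\mathcal M$ the Hardy--Littlewood maximal operator, set
\[
U:=\{\mathcal MH>\lambda\},\qquad d(x):=\dist(x,\R^3\setminus U).
\]
The set $U$ is open and bounded, and
\begin{equation}\label{U}
|U|\le C\lambda^{-1}\int H.
\end{equation}
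Since $d\le|U|^{1/3}$, we may assume $d\le\Delta/100$.

If $x_0\notin U$, Morrey's inequality on balls centered at $x_0$ gives
\[
|\bar u(x)-\bar u(x_0)|\le\delta|x-x_0|\qquad\forall\,x\in\R^3,\qquad\text{where }\delta:=C\lambda^{1/p}.
\]
We take $\lambda$ so small that $\delta\le1/10$. Let $v$ be a $\delta$-Lipschitz map on $\R^3$ that agrees with $\bar u$ outside $U$. Then $|\bar u-v|\le2\delta d$. The map $\id+v$ is a bi-Lipschitz homeomorphism of $\R^3$, and
\begin{equation}\label{close}
w:=(\id+v)^{-1}\circ(\id+\bar u)\qquad\text{satisfies}\qquad|w-\id|\le4\delta d.
\end{equation}
On $\{\rho_1<|x|<\rho_9\}$ we have $\id+\bar u=y$. There, by \eqref{mult} and \eqref{eprop},
\begin{equation}\label{wH}
\Theta(\nabla w)\le C(1+H).
\end{equation}
For $x\in U$, the ball $B_{d(x)}(x)$ lies in a ball of twice its radius centered outside $U$. Therefore
\begin{equation}\label{avg}
\fint_{B_{d(x)}(x)}\Theta(\nabla w)\le C\qquad\text{if }x\in U,\quad\rho_2\le|x|\le\rho_8.
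\end{equation}

\textbf{Step 2 (cutting off $w$).}
Let $\Sigma:=\{|x|\le\rho_5\}$ for the construction of $y^+$, and $\Sigma:=\{|x|\ge\rho_5\}$ for that of $y^-$.

Given a bounded $1$-Lipschitz function $\varrho\ge0$, let $\mathcal Q(\varrho)$ be the family of maximal dyadic cubes with $10\,\ell(Q)\le\min_Q\varrho$. On each of them $10\,\ell(Q)\le\varrho\le24\,\ell(Q)$. Hence $\mathcal Q(\varrho)$ is a graded tiling of $\{\varrho>0\}$. With $\Lambda$ from Lemma \ref{immersion}, take
\[
\varrho:=\min\{d/\Lambda,\ \dist(\cdot,\Sigma)\},\qquad V:=\{\varrho>0\}=U\setminus\Sigma.
\]
Each $Q\in\mathcal Q(\varrho)$ is contained in a unique $\hat Q\in\mathcal Q(d/\Lambda)$, and Lemma \ref{immersion} applies to this assignment.

Call a tile $Q$ \emph{active} if it meets a tile $Q'$ with $\hat Q'\ne Q'$. In that case $\dist(\hat Q',\Sigma)<10\,\ell(\hat Q')\le\max d$, by maximality of $Q'$. So an active tile $Q$ and its cube $\hat Q$ lie in $\{\rho_4<|x|<\rho_6\}$.

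Fix an active $Q$ and rescale $Q$ and $\hat Q$ as in Lemma \ref{immersion}(i). Conjugate $w$ by the homothety used for $\hat Q$, which leaves the values of its gradient unchanged. Before rescaling, $10\Lambda\ell(\hat Q)\le d\le24\Lambda\ell(\hat Q)$ on $\hat Q$. Thus \eqref{close} and \eqref{avg} become
\[
|w-\id|\le C\Lambda\delta\quad\text{on }B_\Lambda,\qquad\int_{B_\Lambda}\Theta(\nabla w)\le C.
\]
Let $N$ be the shell of Lemma \ref{fill}, with $c$ from Lemma \ref{immersion}. As $\mathcal I$ is finite, there are absolute constants $c_1\in(0,c)$ and $c_2>0$ such that, for every $x\in\overline N$, the map $\psi_Q$ is injective on $B_{c_1}(x)$ and
\[
\psi_Q\big(B_{c_1/4}(x)\big)\supset B_{c_2}(\psi_Q(x)).
\]
We now fix $\lambda$ so that $C\Lambda\delta<c_2$. We can then define
\[
w_Q(x):=\big(\psi_Q|_{B_{c_1}(x)}\big)^{-1}\big(w(\psi_Q(x))\big),\qquad x\in\overline N,
\]
and $|w_Q-\id|<c_1/4$. Near each point, $w_Q$ is obtained from $w$ by composing on both sides with fixed smooth diffeomorphisms. Their gradients lie in a compact subset of $\Mp$ that depends only on $\mathcal I$, and $\psi_Q$ has bounded multiplicity on $N$. By \eqref{mult},
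\[
\int_N\Theta(\nabla w_Q)\le C\int_{B_\Lambda}\Theta(\nabla w)\le C.
\]
Apply Lemma \ref{fill} to $w_Q$, and conjugate back by the homothety used for $Q$. This gives a map $\bar w_Q$ on $Q$ with
\begin{equation}\label{cube}
|\bar w_Q-\id|\le C\ell(Q),\qquad\int_Q\Theta(\nabla\bar w_Q)\le C|Q|.
\end{equation}

Define $\tilde w:=\bar w_Q$ on the active tiles, $\tilde w:=w$ on the other tiles, and $\tilde w:=\id$ outside $V$. At a point $x\in\partial Q$, the value assigned by the tile $Q$ is the unique solution $z$ near $x$ of
\[
\psi_Q(z)=w(\psi_Q(x)).
\]
This is also true for the tiles that are not active, by Lemma \ref{immersion}(iii). By Lemma \ref{immersion}(ii) and the margin between $c_1/4$ and $c_1$, adjacent tiles assign the same value. Hence $\tilde w$ is continuous in $V$, and $\tilde w\in W^{1,p}(V,\R^3)$ by \eqref{cube}.

By \eqref{close} and \eqref{cube} we also have $|\tilde w-\id|\le C\varrho$. So $\tilde w-\id$ is continuous on $\R^3$ and vanishes outside $V$, and therefore it belongs to $W^{1,p}(\R^3,\R^3)$. By construction,
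\begin{equation}\label{sides}
\tilde w=\id\quad\text{on }\Sigma\cup(\R^3\setminus U),\qquad\tilde w=w\quad\text{on }\{\dist(\cdot,\Sigma)\ge\Delta/10\}.
\end{equation}
On the shell $T:=\{\rho_2<|x|<\rho_8\}$, estimates \eqref{cube}, \eqref{wH} and \eqref{U} give
\begin{equation}\label{onU}
\int_{T\cap U}\Theta(\nabla\tilde w)\le C|U|+C\int H\le C\int H.
\end{equation}

\textbf{Step 3 (cutting off $v$).}
Let $\eta:=\min\{1,10\dist(\cdot,\Sigma)/\Delta\}$. Since $|v|\le|\bar u|+2\delta d\le\Delta/50$, the map $\eta v$ is $\frac12$-Lipschitz. Set
\[
\tilde y:=(\id+\eta v)\circ\tilde w\qquad\text{on }T.
\]
By \eqref{sides}, $\tilde y=\id$ near the boundary sphere of $T$ that lies in $\Sigma$. Near the other boundary sphere, $\tilde w=w$ and $\eta\circ w=1$ by \eqref{close}, so $\tilde y=(\id+v)\circ w=y$. Extend $\tilde y$ to $B_1$ by $\id$ and $y$ accordingly.

On $T\cap U$ we have $e_I(\nabla\tilde y)\le C\,\Theta(\nabla\tilde w)$ by \eqref{mult}. On $T\setminus U$ we have $\tilde y=\id+\eta v=\id+\eta\bar u$. Thus, a.e.\ on this set, $|\nabla\tilde y-I|\le\frac12$ and
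\[
e_I(\nabla\tilde y)\le C|\nabla(\eta\bar u)|^2\le CH.
\]
Together with \eqref{onU}, this proves \eqref{cut} for $y^\pm:=\tilde y$.
\end{proof}

We now derive a Caccioppoli inequality. In the next two lemmas the hypotheses of Theorem \ref{TH2} on $\W$ are in force, and $K\subset\mathcal O$ is compact.

\begin{lemma}\label{cacc}
There is $\vartheta\in(0,1)$ such that for all $0<\rho<R<1$ there is $\eps>0$ with the following property. Let $y$ be a minimizer in $B_1$ with bounded body force $f$, and let $a$ be an affine map with gradient $A\in K$. If $\int_{B_1}\big(e_A(\nabla y)+|y-a|^2\big)\le\eps$, then
\[
\int_{B_\rho}e_A(\nabla y)\le\vartheta\int_{B_R}e_A(\nabla y)+\int_{B_R}\frac{|y-a|^2}{(R-\rho)^2}+R^5\|f\|_\infty^2.
\]
\end{lemma}

\begin{proof}
Let $G_A(F):=\W(F)-\W(A)-D\W(A):(F-A)$. Taylor's formula near $A$ and \eqref{W2} away from $A$ give
\[
|G_A(F)|\le Ce_A(F),\qquad e_A(F)\le CG_A(F)+C'\min\{1,|F-A|^2\}.
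\]
By the second inequality and \eqref{W3},
\begin{equation}\label{qc}
\int_{B_R}e_A(\nabla z)\le C\int_{B_R}G_A(\nabla z)\qquad\forall\,z\in a+W_0^{1,p}(B_R,\R^3).
\end{equation}
Put
\[
X:=\int_{B_\rho}e_A(\nabla y),\qquad D:=\int_{B_R\setminus B_\rho}\Big(e_A(\nabla y)+\frac{|y-a|^2}{(R-\rho)^2}\Big).
\]
Apply Theorem \ref{TH3} to $a^{-1}\circ y$ and compose the resulting maps with $a$. This gives $y^\pm$ as in that theorem, with $a$ in place of $\id$, and $\int_{B_R\setminus B_\rho}e_A(\nabla y^\pm)\le CD$ by \eqref{eprop}. From \eqref{qc} with $z=y^-$,
\[
X\le C\int_{B_R}G_A(\nabla y^-)\le C\int_{B_R}G_A(\nabla y)+C'D.
\]
Since $y^+=y$ on $\partial B_R$, minimality and the Poincar\'e inequality give
\[
\int_{B_R}G_A(\nabla y)\le\int_{B_R}G_A(\nabla y^+)+\int_{B_R}f\cdot(y-y^+)\le CD+CR^{5/2}\|f\|_\infty(X+D)^{1/2}.
\]
By Young's inequality, $X\le C_1(D+R^5\|f\|^2_\infty)$ with $C_1$ independent of $\rho$ and $R$. Adding $C_1X$ to both sides proves the claim with $\vartheta=C_1/(C_1+1)$.
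\end{proof}

For a ball $B_\rho(x)\Subset\Omega$ write
\[
A_{x,\rho}:=\fint_{B_\rho(x)}\nabla y,\qquad Y(x,\rho):=\fint_{B_\rho(x)}e_{A_{x,\rho}}(\nabla y)+\rho^2\|f\|^2_{L^\infty(B_\rho(x))}.
\]

\begin{lemma}\label{decay}
For every $\gamma\in(0,1)$ there are $\theta\in(0,1/4)$ and $\eps_1>0$ such that, for every minimizer, the conditions $A_{x,\rho}\in K$ and $Y(x,\rho)\le\eps_1$ imply $Y(x,\theta\rho)\le\theta^{2\gamma}\,Y(x,\rho)$.
\end{lemma}

\begin{proof}
Fix $\gamma'\in(\gamma,1)$ and $\theta\in(0,1/4)$, and suppose that no $\eps_1$ works. After rescaling, we find minimizers $y_j$ in $B_1$ with zero mean, body forces $f_j$ and mean gradients $A_j\to A\in K$, such that
\begin{equation}\label{contra}
0<\eps_j^2:=Y_j(0,1)\to0,\qquad Y_j(0,\theta)>\theta^{2\gamma}\eps_j^2.
\end{equation}
By \eqref{eprop}, along a subsequence $u_j:=(y_j-A_jx)/\eps_j$ converges to some $u$ weakly in $H^1$ and strongly in $L^2$, with $\|u\|_{H^1}\le C$. Also $f_j/\eps_j$ converges weakly$^*$ in $L^\infty$ to some $\bar f$ with $|\bar f|\le1$. Moreover $A_j^{-1}y_j\to\id$ in $W^{1,p}$, hence uniformly.

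\textbf{Step 1 (the limit equation).}
Let $\zeta\in C_c^\infty(B_1,\R^3)$ and $\zeta_j:=\zeta(A_j^{-1}y_j)$. For large $j$ the map $\zeta_j$ has compact support in $B_1$, and $\nabla\zeta_j=X_j\nabla y_j$ with $X_j$ uniformly bounded. By \eqref{W2} and \eqref{mult}, the derivative of $\W((I+tX_j)\nabla y_j)$ with respect to $t$ is bounded by $C\,\Theta(\nabla y_j)$ for small $|t|$. We may therefore differentiate the energy of $y_j+t\zeta_j$ at $t=0$, and we obtain
\[
\int_{B_1}\big(D\W(\nabla y_j)-D\W(A_j)\big):\nabla\zeta_j=\int_{B_1}f_j\cdot\zeta_j.
\]
Fix a small $\delta>0$ and let $E_j:=\{|\nabla y_j-A_j|\le\delta\}$. Outside $E_j$ the integrand on the left is bounded by $C_\delta\,e_{A_j}(\nabla y_j)$, so it contributes $O(\eps_j^2)$. On $E_j$,
\[
\big|D\W(\nabla y_j)-D\W(A_j)-\eps_jD^2\W(A_j)\nabla u_j\big|\le\omega(\delta)\,\eps_j|\nabla u_j|,
\]
where $\omega$ is a modulus of continuity of $D^2\W$ near $K$. Furthermore $\mathbf 1_{E_j}\nabla\zeta_j\to\nabla\zeta$ in $L^2$. Divide by $\eps_j$, let $j\to\infty$ and then $\delta\to0$. This yields
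\[
-\dive\big(D^2\W(A)\nabla u\big)=\bar f\qquad\text{in }B_1.
\]
By \eqref{W3}, this constant coefficient system satisfies the strict Legendre--Hadamard condition, uniformly for $A\in K$. Interior estimates give $\|u\|_{C^{1,\gamma'}(B_{1/2})}\le C$. Hence the first order Taylor polynomial $l$ of $u$ at $0$ satisfies
\[
\int_{B_{2\theta}}|u-l|^2\le C\theta^{5+2\gamma'}.
\]

\textbf{Step 2 (decay).}
Let $a_j(x):=A_jx+\eps_jl(x)$, with gradient $A_j'$, and define
\[
m(\rho):=\limsup_{j\to\infty}\eps_j^{-2}\int_{B_\rho}e_{A_j'}(\nabla y_j).
\]
The function $m$ is bounded by \eqref{eprop}. Fix $\theta\le\rho<R\le2\theta$. For large $j$, Lemma \ref{cacc} applies to $y_j$ and $a_j$, with $K$ replaced by a compact neighborhood of it in $\mathcal O$. Therefore
\[
m(\rho)\le\vartheta\,m(R)+\frac{C\theta^{5+2\gamma'}}{(R-\rho)^2}+C\theta^5\qquad\text{whenever }\theta\le\rho<R\le2\theta.
\]
The standard iteration lemma \cite[Lemma 6.1]{G} removes the term $\vartheta\,m(R)$ at the price of a constant factor, and gives $m(\theta)\le C\theta^{3+2\gamma'}$. By \eqref{eprop} and Jensen's inequality, we may replace $A_j'$ by the mean of $\nabla y_j$ on $B_\theta$. Thus
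\[
\limsup_{j\to\infty}\eps_j^{-2}\,Y_j(0,\theta)\le C_*\theta^{2\gamma'},
\]
where $C_*$ depends only on $\W$, $K$ and $\gamma'$. This contradicts \eqref{contra} if $\theta$ was chosen with $C_*\theta^{2\gamma'}<\theta^{2\gamma}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TH2}]
Let $K'\subset\mathcal O$ be a compact neighborhood of $K$, and take $\theta$, $\eps_1$ from Lemma \ref{decay} applied to $K'$. Let $x\in B_{R/2}(x_0)$ and $R_k:=\theta^kR/2$. For $\eps_0$ small, \eqref{eprop} gives
\[
|A_{x,R_0}-A|^2+Y(x,R_0)\le CY.
\]
As long as $A_{x,R_k}\in K'$ and $Y(x,R_k)\le\eps_1$, we have
\[
Y(x,R_{k+1})\le\theta^{2\gamma}\,Y(x,R_k),\qquad|A_{x,R_{k+1}}-A_{x,R_k}|^2\le C\theta^{-3}\,Y(x,R_k).
\]
The increments of the means are thus bounded by a geometric series with sum $C\sqrt Y$. If $\eps_0$ is small, induction shows that for every $k$
\[
|A_{x,R_k}-A|\le C\sqrt Y,\qquad A_{x,R_k}\in K',\qquad\fint_{B_{R_k}(x)}|\nabla y-A_{x,R_k}|^2\le C\,Y(x,R_k)\le C\theta^{2\gamma k}\,Y.
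\]
Campanato's characterization of H\"older continuity concludes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{TH1}]
Let $\Omega_0$ be the largest open set on which $y$ is $C^1$ with positive Jacobian. Almost every $x_0\in\Omega$ is a Lebesgue point of both $\nabla y$ and $\Theta(\nabla y)$, with $A:=\nabla y(x_0)\in\Mp$. Since
\[
e_A(F)\le|\Theta(F)-\Theta(A)|+\Theta(A)\,|F-A|,
\]
at such a point $\fint_{B_R(x_0)}e_A(\nabla y)\to0$ as $R\to0$. Theorem \ref{TH2} then shows that $x_0\in\Omega_0$. It also applies at every point of $\Omega_0$, for every $\gamma<1$.

If $\varphi$ is smooth and supported in a small ball of $\Omega_0$, then on that ball the gradient of $y+t\varphi$ stays in a compact subset of $\Mp$ for small $|t|$. Differentiation at $t=0$ gives \eqref{EL}. Higher regularity of a $C^{1,\gamma}$ solution follows from Schauder theory for Legendre--Hadamard systems, see \cite[Chapter 10]{G}.
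\end{proof}

The corollaries use the rigidity estimate of \cite{FJM}: on a bounded Lipschitz domain, for each $z\in H^1$ there is $\mathbf R\in SO(3)$ with
\begin{equation}\label{rig}
\|\nabla z-\mathbf R\|_{L^2}\le C\,\|\dist(\nabla z,SO(3))\|_{L^2}.
\end{equation}

\begin{proof}[\bf Proof of Corollary \ref{CR1}]
We first show, in the spirit of \cite{CDKM}, that \eqref{W3} holds on a neighborhood of $I$. By \eqref{W4} we have $D\W(I)=0$, so $G_I=\W$ in the notation of Lemma \ref{cacc}. We claim that, as $A\to I$ and uniformly in $X$,
\begin{equation}\label{nearI}
G_A(A+X)\ge\tfrac{c_0}2\dist(I+X,SO(3))^2-o(1)\,|X|^2.
\end{equation}
For $|X|\le1/2$, uniform continuity of $D^2\W$ gives $|G_A(A+X)-\W(I+X)|\le o(1)|X|^2$, and \eqref{W4} applies. For $|X|>1/2$, we use \eqref{W4} at $A+X$ together with $|A-I|^2+\W(A)+|D\W(A)||X|\le o(1)|X|^2$. This proves \eqref{nearI}.

If $\varphi\in W_0^{1,p}(B_1,\R^3)$, then $\nabla\varphi$ has zero mean, and \eqref{rig} gives
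\[
\int_{B_1}|\nabla\varphi|^2\le C\int_{B_1}\dist(I+\nabla\varphi,SO(3))^2.
\]
Integrating \eqref{nearI} with $X=\nabla\varphi$, we obtain \eqref{W3} for $A$ near $I$.

Next, \eqref{W2} and $\W\ge0$ imply $e_I(F)\le C(\W(F)+|F-I|^2)$. Hence $\int_\Omega e_I(\nabla y_h)\le Ch^2$. Cover $\overline{\Omega'}$ by finitely many balls whose doubles are compactly contained in $\Omega$. For small $h$, Theorem \ref{TH2} applies on each double with $A=I$, with $Y\le Ch^2$ and with an exponent $\gamma'\in(\gamma,1)$. Thus $u_h$ is bounded in $C^{1,\gamma'}$ on each ball of the cover, and so it converges to $u_*$ in $C^{1,\gamma}$. In particular $\det\nabla y_h>0$ there, and the equation follows as in Theorem \ref{TH1}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{CR2}]
By \cite[Lemmas 4.2, 4.3 and 4.6]{MOP}, problem \eqref{constr} has solutions, and $\mathbb Eu_h\rightharpoonup\mathbb Eu_*$ in $L^2$ if $M$ is large. Korn's inequality and the normalization give $u_h\rightharpoonup u_*$ in $H^1$. It remains to check the energy bound and that $y_h$ is a minimizer in the sense of Definition \ref{defmin}.

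Let $z=\id+hu$ agree with $y_h$ outside a ball $B\Subset\Omega$, and suppose that $\mathcal G(z;h\mathcal L)\le\mathcal G(y_h;h\mathcal L)$. Comparison with $\id$ shows that the right-hand side is nonpositive. Since $\mathcal L$ vanishes on constants,
\[
\mathcal E:=\int_\Omega\W(\nabla z)\le h^2\mathcal L(u)\le Ch^2\|\nabla u\|_{L^2}.
\]
The mean $\bar F$ of $\nabla z$ equals that of $\nabla y_h$. It is symmetric by the constraint on the curl, and positive definite for small $h$. So the rotation closest to $\bar F$ is $I$. If $\mathbf R$ is given by \eqref{rig}, then \eqref{W4} yields
\[
|\bar F-I|\le|\bar F-\mathbf R|\le C\sqrt{\mathcal E},\qquad\text{and hence}\qquad h\|\nabla u\|_{L^2}\le C\sqrt{\mathcal E}.
\]
Combining the two estimates, we get $\|\nabla u\|_{L^2}\le C_2$ and $\mathcal E\le C_2h^2$, with $C_2$ independent of $M$ and $h$.

If $M\ge C_2$, then $u$ is admissible in \eqref{constr}, so $z$ cannot have smaller energy than $y_h$. Thus $y_h$ is a minimizer with body force $hf$. The choice $z=y_h$ gives the energy bound, and Corollary \ref{CR1} applies.
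\end{proof}

\section{A nonempty exceptional set: an example}\label{example}

In Theorem \ref{TH1} one cannot take $\Omega_0=\Omega$ in general, even with polynomial boundary data on a ball. The example is a variant of a map considered by Ball \cite{B2}. Let $\W$ be as in \eqref{ogden}, $f=0$, $\Omega=B_1$ and
\[
y_0(x):=\big(x_1,\ x_2,\ (x_1^2+x_2^2)\,x_3\big).
\]
Since $\det\nabla y_0=x_1^2+x_2^2$, the map $y_0$ has finite energy. By \cite{B1} there is a minimizer $y$ with $y=y_0$ on $\partial\Omega$. Writing $\bar z=(z_1,z_2)$, let
\[
D:=\big\{z\in\R^3:\ 0<|\bar z|<1,\ |z_3|<|\bar z|^2\sqrt{1-|\bar z|^2}\big\}.
\]
The map $y_0$ sends $\partial\Omega$ onto $\partial D$ and identifies the two poles. Its degree, which is also the degree of $y$, is $1$ in $D$ and $0$ outside $\overline D$.

Suppose that $\Omega_0=\Omega$. Then $y$ is an orientation-preserving local diffeomorphism. By the degree formula it takes no value outside $\overline D$, and it takes each value in $D$ exactly once. Being open, it maps $\Omega$ into the interior of $\overline D$, which is $D$. So $y$ is a homeomorphism of a ball onto $D$. This is impossible, because $D$ retracts onto a circle.

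\end{document}
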